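\documentclass[notitlepage]{article}
\usepackage{amsmath,amssymb}

\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\ab}{\mathfrak a}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Or}{\mathcal O}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title{Killing Tensors, Moment Map and Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all Killing tensors, that is, first integrals of the geodesic flow polynomial in velocities, on an arbitrary simply connected Riemannian symmetric space. In the absence of a flat factor they form a free module over the invariant integrals, and the quotient is the algebra of regular functions on one nilpotent orbit. This gives their number in every degree. It also gives a complete answer to a question of Bolsinov, Matveev, Miranda and Tabachnikov. All Killing tensors are polynomials in Killing vector fields if and only if no factor of the space is, up to duality, a quaternionic Grassmannian $Sp(m+n)/Sp(m)Sp(n)$ with $n\ge m+2$ or one of five exceptional spaces.
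\end{abstract}

{\small
\centerline{{\bf Key words:} Killing tensors, geodesic flows, symmetric spaces,}
\centerline{moment map, nilpotent orbits}
}

\section{Introduction}

Our aim is to find all polynomial integrals of the geodesic flow on a Riemannian symmetric space, and to decide for which spaces they can be expressed through the linear ones.

Let $Q$ be a connected Riemannian manifold. We identify $TQ$ with $T^*Q$ by the metric.

\begin{definition}{\rm
A {\it Killing tensor of degree $d$} is a smooth function on $TQ$ which is a homogeneous polynomial of degree $d$ on each fibre and is constant along the geodesic flow. It is {\it decomposable} if it is a polynomial with constant coefficients in Killing tensors of degree one, that is, in Killing vector fields.}
\end{definition}

On spaces of constant curvature all Killing tensors are decomposable (Takeuchi [23], Thompson [24]). The same is true on complex projective spaces (see Eastwood [6]). Bolsinov, Matveev, Miranda and Tabachnikov [2] asked whether it is true on every symmetric space. Matveev and Nikolayevsky [17] showed that it is not: there are indecomposable quadratic Killing tensors on $\mathbb HP^n$, $n\ge3$, and on the Cayley plane $\mathbb OP^2$.

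This left the problem of determining the spaces for which the answer is positive. The reduction to irreducible compact spaces and the quadratic tensors in rank one are treated in [18]. Quadratic tensors in higher rank are studied in [7, 19]; in particular, they are decomposable on the classical compact groups. As far as we know, no irreducible space of rank greater than one has been treated in all degrees. We prove the following.

\begin{theorem}
Let $Q$ be a simply connected Riemannian symmetric space, or a connected open subset of such a space. All Killing tensors on $Q$ are decomposable if and only if none of the irreducible factors of the space is, up to scaling and passage to the noncompact dual, in the following list:
$$
\begin{array}{l|c}
\mbox{space} & \mbox{degree of an indecomposable tensor}\\ \hline
Sp(m+n)/Sp(m)Sp(n),\ m\ge1,\ n\ge m+2 & 2m\\
F_4/Spin(9) & 2\\
E_6/F_4 & 2\\
E_6/Spin(10)U(1) & 3\\
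E_7/E_6U(1) & 3\\
E_8/E_7SU(2) & 5
\end{array}
$$
\end{theorem}

The starting point is an idea of Bolsinov and Jovanovi\'c [1]. For a proper Hamiltonian action, the functions of the moment map and the invariant functions have Hamiltonian vector fields that span skew-orthogonal complements of each other at a general point. In [1] this is used to show that the two families together contain enough integrals. We use it to show that there are no others. A Killing tensor is only required to commute with the energy, but it turns out to commute with all invariant functions, and so it is a function of the moment map. What remains is to see when this function is a polynomial.

The paper contains the following results:

\begin{itemize}
\item Killing tensors on a symmetric space, local or global, are identified with solutions of an algebraic equation (section 1), and are shown to be functions of the moment map (section 2).

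\item We find the structure of the algebra of Killing tensors and its dimension in every degree, and derive a criterion for decomposability (section 3).

\item We write down indecomposable tensors on the spaces of the list other than the Cayley plane (section 4). We claim no novelty for the quadratic ones; see [7, 17].

\item We check the criterion for all remaining spaces and prove theorem 0.1 (section 5).
\end{itemize}

On the algebraic side, the closest work is that of Knop [11, 12], who studied the integral closure of the algebra of collective polynomials on the cotangent bundle of any $G$--variety, and the flows of the invariant functions. The argument of section 3 follows Kostant's treatment of covariants [13] and uses the slice of Kostant and Rallis [14]. Normality of invariant subvarieties of a Lie algebra was studied by related methods by Richardson [22] and Broer [4]. The final case check rests on theorems of Helgason, Kostant, Kraft and Procesi, and Broer, which are stated in section 5.

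Groups and Lie algebras are complex unless they carry the subscript $0$. The centralizers of $\xi$ in $G,\g,\kk,\p$ are written $G_\xi,\g_\xi,\kk_\xi,\p_\xi$. The space of $H$--fixed vectors in a module $V$ is $V^H$, and $\C[X]$ is the algebra of regular functions on a variety $X$. We allow Killing tensors to take complex values, which does not affect decomposability.

\section{Killing tensors and covariants}

Let $Q=G_0/K_0$ be a simply connected symmetric space without a flat factor. Here $G_0$ is simply connected, $K_0$ is connected, and $\g_0=\kk_0+\p_0$ is the semisimple Lie algebra of all Killing vector fields [8]. The metric comes from a non-degenerate invariant form $\langle\cdot,\cdot\rangle$ on $\g_0$. Tangent vectors are written $g\xi$, with $g\in G_0$ and $\xi\in\p_0=T_oQ$. The geodesic flow and the moment map are
$$
g\xi\mapsto g\exp(t\xi)\,\xi,\qquad \Phi(g\xi)=\Ad_g\xi .
$$

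Let $\g=\kk+\p$ be the complexification, $G$ the simply connected group with Lie algebra $\g$, and $K\subset G$ the connected subgroup with Lie algebra $\kk$. Denote by $\K$ the algebra of all $F\in\C[G\times\p]$ such that
$$
F(gk,\xi)=F(g,\Ad_k\xi),\qquad F(g\exp(t\xi),\xi)=F(g,\xi)
\leqno(1.1)
$$
for $k\in K$, $t\in\C$. It is graded by the degree in $\xi$. Let $\D\subset\K$ be the subalgebra generated by the functions $\langle\eta,\Ad_g\xi\rangle$, $\eta\in\g$.

For a finite-dimensional $G$--module $V$, let $\K_V$ be the space of $K$--equivariant polynomial maps $\varphi:\p\to V$ satisfying
$$
\xi\cdot\varphi(\xi)=0,\qquad \xi\in\p .
\leqno(1.2)
$$
The Peter--Weyl theorem gives
$$
\K=\bigoplus_{V\ \mathrm{irreducible}}V^*\otimes\K_V,
\leqno(1.3)
$$
where $\lambda\otimes\varphi$ corresponds to the function $\lambda(g\varphi(\xi))$. In particular, the invariant integrals are
$$
\K^G=J:=\C[\p]^K .
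$$

We shall use the classical fact that a Killing tensor of degree $d$ on a connected manifold is determined by its $d$--jet at one point (see [24]).

\begin{lemma}
For every connected open set $U\subset Q$, restriction identifies $\K$ with the algebra generated by all Killing tensors on $U$. The decomposable tensors correspond to $\D$.
\end{lemma}

{\it Proof.}
By (1.1) and the homomorphism $G_0\to G$, a homogeneous element of $\K$ defines a Killing tensor on $Q$. Restriction to $U$ is injective, since open subsets of $G_0\times\p_0$ have Zariski dense image in $G\times\p$.

For surjectivity we may assume $o\in U$. The Killing tensors of degree $d$ on $U$ form a finite-dimensional $\g$--module, so this module is spanned by the images of homomorphisms $\lambda\mapsto F_\lambda$ from irreducible modules $V^*$. Given one of them, define $\varphi$ by $\lambda(\varphi(\xi))=F_\lambda(\xi)$, $\xi\in T_oQ$. The map $\varphi$ is polynomial and $\kk$--equivariant. Integrating the action of $\g_0$ gives $F_\lambda(g\xi)=\lambda(g\varphi(\xi))$ for $g$ near the identity. Constancy along geodesics now gives (1.2). Thus $F_\lambda$ agrees with an element of $\K$ near $o$, and hence on $U$.

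In particular, Killing vector fields on $U$ extend to $Q$ and belong to $\g$. This proves the last statement. q.e.d.

\begin{lemma}
The Killing tensors on a connected open subset of $Q\times\R^k$ generate the tensor product of $\K$ and the algebra of Killing tensors of $\R^k$.
\end{lemma}

{\it Proof.}
Let $x,v$ be the coordinates and velocities on $\R^k$. Affine vector fields on $\R^k$ act on the finite-dimensional space of Killing tensors of degree $d$. Translations act nilpotently, because each of them is its own commutator with a dilation. So the tensors are polynomial in $x$. As in lemma 1.1, they are sums of functions $\lambda(g\varphi(\xi,x,v))$, where $\varphi$ is polynomial, $K$--equivariant, and satisfies
$$
\xi\cdot\varphi+\sum v_i\,\partial\varphi/\partial x_i=0 .
$$
Fix a semisimple $\xi$. On $V\otimes\C[x,v]$ the operator $\xi$ is semisimple, the operator $\sum v_i\partial/\partial x_i$ is locally nilpotent, and the two commute. Hence both terms vanish. Semisimple elements are dense in $\p$, so both terms vanish for all $\xi$. The common kernel of the two operators is the tensor product of their kernels. q.e.d.

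\medskip

All Killing tensors on $\R^k$ are decomposable [23, 24]. Therefore a flat factor has no effect on theorem 0.1, and from now on we assume there is none. The problem is to decide when $\K=\D$. It depends only on the complex pair $(\g,\kk)$, so the answer is the same for dual spaces.

\section{Moment map. Collective integrals}

Let $\ab\subset\p$ be a Cartan subspace, $r=\dim\ab$, and let $L$ be the centralizer of $\ab$ in $G$. We recall some results of Kostant and Rallis [14]. For every $\xi\in\p$,
$$
\dim\kk_\xi-\dim\p_\xi=\dim\kk-\dim\p,\qquad \dim\p_\xi\ge r .
$$
The element $\xi$ is {\it regular} if $\dim\p_\xi=r$. Equivalently, $\dim\g_\xi$ takes its least value on $\p$, which is $\dim L$. The regular semisimple elements form a dense open set, and each of them is $K$--conjugate to an element of $\ab$. For a regular $\xi\in\ab$ we have $\p_\xi=\ab$, and $G_\xi=L$ is a connected Levi subgroup. The algebra $J$ is freely generated by homogeneous polynomials of degrees $d_1,\dots,d_r$, the degrees of the restricted Weyl group. We write $J_+$ for its ideal of elements without constant term.

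According to [1, theorem 2.1], the Hamiltonian vector fields of invariant functions span $\ker d\Phi$ at a general point. In our situation the flow of $I\in J$ is
$$
(g,\xi)\mapsto\big(g\exp(t\nabla I(\xi)),\xi\big).
$$
For a regular $\xi\in\ab$ these flows move $g$ in the directions of $\ab=\g_\xi/\kk_\xi$, which are the directions of the fibre of $\Phi$. The next theorem says that an integral of the geodesic flow alone is already constant in all these directions.

\begin{theorem}
If $\varphi\in\K_V$ and $\xi\in\p$ is regular and semisimple, then $\varphi(\xi)\in V^{G_\xi}$. Thus every Killing tensor commutes with $J$, and on each orbit $G\times\{\xi\}$ of such an element it depends only on $\Phi=\Ad_g\xi$.
\end{theorem}

{\it Proof.}
We may assume $\xi\in\ab$. The space $\ab$ acts diagonally on $V$ with finitely many weights. If no non-zero weight vanishes at $\xi$, then (1.2) implies $\ab\cdot\varphi(\xi)=0$. By continuity this holds for all $\xi\in\ab$. Equivariance gives $\kk_\xi\cdot\varphi(\xi)=0$. For regular $\xi$ we have $\g_\xi=\kk_\xi+\ab$, and $G_\xi$ is connected. q.e.d.

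\begin{remark}{\rm
For compact $Q$ this is the fact that a general geodesic is dense in a maximal flat torus.}
\end{remark}

\section{The algebra of Killing tensors}

To pass from semisimple elements to all of $\p$ we need three more results of [14]. Let $\tilde K\supset K$ be the group of all $g\in G$ for which $\Ad_g$ preserves both $\kk$ and $\p$.

\begin{itemize}
\item[(i)] There is an $\mathfrak{sl}_2$--triple $(e,h,f)$ with $h\in\kk$ and with $e,f\in\p$ regular.

\item[(ii)] Put $\Sigma=e+\p_f$. Then $J=\C[\p]^{\tilde K}$, the restriction $J\to\C[\Sigma]$ is an isomorphism, and $\Ad_{\tilde K}\Sigma$ is the set $\p^{\rm reg}$ of regular elements.

\item[(iii)] The fibres of $\p\to\mathrm{Spec}\,J$ have pure dimension $\dim\p-r$. Regular elements are dense in every fibre, and a general fibre consists of regular semisimple elements.
\end{itemize}

By (iii), the complement of $\p^{\rm reg}$ has codimension at least two.

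Let $\gamma(t)=t^h\in K$. The action $t\circ s=t^2\Ad_{\gamma(t)^{-1}}s$ preserves $\Sigma$ and contracts it to $e$ as $t\to0$. We have $[\kk,e]+\p_f=\p$, and the contraction then gives $[\kk,s]+\p_f=\p$ for all $s\in\Sigma$. Hence the map
$$
\tilde K\times\Sigma\to\p^{\rm reg},\qquad (k,s)\mapsto\Ad_ks
\leqno(3.1)
$$
is smooth and surjective.

Put $\Or=\Ad_Ge$. This nilpotent orbit is a cone, so $\C[\Or]=\C[G]^{G_e}$ is graded. Let $C$ be the centralizer of the triple in $G$. Then $G_e$ is the product of $C$ and a connected unipotent group [5].

\begin{lemma}
The element $e$ is even, the group $G_h$ is conjugate to $L$, and $C$ fixes $\Sigma$ pointwise.
\end{lemma}

{\it Proof.}
Let $\g(j)$ be the eigenspaces of $\mathrm{ad}\,h$. The element $e+f\in\p$ is conjugate to $h$. Since $e$ is regular,
$$
\dim\g(0)+\dim\g(1)=\dim\g_e\le\dim\g_{e+f}=\dim\g(0).
$$
So $\g(1)=0$, which means that $e$ is even, and $e+f$ is regular semisimple. Hence $G_h$ is conjugate to $L$, and $G_{e+f}$ fixes the Cartan subspace $\p_{e+f}$ pointwise.

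The group $C$ lies in $G_{e+f}$ and commutes with $\gamma(t)$. Therefore it fixes $\Ad_{\gamma(t)}\p_{e+f}=\p_{f+t^4e}$ pointwise for all $t\ne0$. These spaces have the same dimension $r$ as $\p_f$, so they tend to $\p_f$ as $t\to0$. Thus $C$ fixes $\p_f$, and it also fixes $e$. q.e.d.

\medskip

Let $P$ be the parabolic subgroup with Lie algebra $\sum_{j\ge0}\g(j)$. Choose a Cartan subalgebra containing $h$ and positive roots that are non-negative on $h$. Let $W$ be the Weyl group of $\g$ and $\rho$ the half-sum of the positive roots. For a dominant weight $\mu$ put
$$
m_\mu(t)=\sum_{w\in W}\mathrm{sgn}(w)\,\wp_t\big(w(\mu+\rho)-\rho\big),
\qquad
\sum_\nu\wp_t(\nu)e^\nu=\prod_{\alpha(h)>0}\frac1{1-te^\alpha}.
$$

We use the following known description of the functions on an even orbit (see [10, 20]). The map $T^*(G/P)\to\overline\Or$ is a resolution of singularities, and the structure sheaf of $T^*(G/P)$ has no higher cohomology. Hence $\C[\Or]=\C[T^*(G/P)]$, and by Bott's theorem $m_\mu(t)$ is the graded multiplicity of $V_\mu^*$ in $\C[\Or]$. The ungraded multiplicities are those of $\C[G/G_h]$. By lemma 3.1 this means that
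$$
\dim V^{G_e}=\dim V^L
\leqno(3.2)
$$
for every $V$.

\begin{theorem}
The algebra $\K$ is a free $J$--module. The map $F\mapsto F(\cdot,e)$ induces an isomorphism of graded algebras and $G$--modules
$$
\K/J_+\K\cong\C[\Or],
$$
which takes Killing vector fields to the linear functions on $\Or\subset\g$.
\end{theorem}

{\it Proof.}
Fix $V$, and for $s\in\Sigma$ put
$$
E_s=\{v\in V^C:\ \g_s\cdot v=0\}.
$$
We first show that these spaces form a vector bundle. The algebras $\g_s$ have constant dimension, so they form a vector bundle over $\Sigma$. Thus $E_s$ is the kernel of a morphism of vector bundles, and $\dim E_s$ is upper semicontinuous.

At $s=e$ we have $E_e=V^{G_e}$. Since $E_{t\circ s}=\gamma(t)^{-1}E_s$, the contraction gives $\dim E_s\le\dim V^{G_e}$ for all $s$. For a general $s$, which is semisimple, the group $G_s$ is connected and conjugate to $L$, and it contains $C$ by lemma 3.1. So $E_s=V^{G_s}$ for general $s$, and $\dim E_s\ge\dim V^L$ for all $s$. By (3.2) the dimension is constant. We obtain a subbundle $E\subset\Sigma\times V$.

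Let $\varphi\in\K_V$. By theorem 2.1, $\varphi(s)\in E_s$ for general $s\in\Sigma$, hence for all $s$. So restriction defines a homomorphism of $J$--modules
$$
\K_V\to\Gamma(\Sigma,E).
\leqno(3.3)
$$
It is injective, because $\Ad_K\Sigma$ contains an open subset of $\p$.

To prove that it is surjective, take a section $\sigma$ and consider the morphism
$$
\psi:\tilde K\times\Sigma\to V,\qquad\psi(k,s)=k\sigma(s).
$$
Suppose $\Ad_ks=\Ad_{k'}s'$. Then $s=s'$ by (ii), and $k^{-1}k'\in G_s$. If $s$ is semisimple, then $\sigma(s)\in V^{G_s}$, and so $\psi(k,s)=\psi(k',s')$. The fibre square of the map (3.1) is smooth over $\p$. It is therefore reduced, and its part lying over the regular semisimple elements is dense. Hence the two pull-backs of $\psi$ to the fibre square coincide, and $\psi$ descends to a morphism $\varphi:\p^{\rm reg}\to V$.

This morphism extends to a polynomial map on $\p$, since the complement of $\p^{\rm reg}$ has codimension at least two. It is $K$--equivariant and restricts to $\sigma$. It satisfies (1.2) because $s\in\g_s$. Thus (3.3) is an isomorphism.

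It follows that $\K_V$ is a finitely generated projective module over $J=\C[\Sigma]$. Being graded, it is free. The ideal $J_+$ is the ideal of the point $e\in\Sigma$, so evaluation at $e$ gives
$$
\K_V/J_+\K_V\cong E_e=V^{G_e}.
$$
Summing over $V$ in (1.3), we see that the algebra homomorphism $F\mapsto F(\cdot,e)$ maps $\K$ onto $\C[G]^{G_e}$ with kernel $J_+\K$. It preserves degrees because $F(g\gamma(t),e)=F(g,t^2e)$. Finally, it sends $\langle\eta,\Ad_g\xi\rangle$ to $\langle\eta,\Ad_ge\rangle$. q.e.d.

\begin{corollary}
The algebra $\K$ is finitely generated. If $\K_d$ is the space of Killing tensors of degree $d$, then
$$
\sum_d\dim\K_d\;t^d=\frac{\sum_\mu m_\mu(t)\dim V_\mu}{(1-t^{d_1})\cdots(1-t^{d_r})}.
$$
The term with index $\mu$ counts the tensors of type $V_\mu^*$.
\end{corollary}

{\it Proof.}
The algebra $\K$ is generated by the generators of $J$ and homogeneous lifts of generators of $\C[\Or]$. The formula follows from freeness. q.e.d.

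\begin{remark}{\rm
Let $Q$ be a compact simple group of dimension $N$ with a bi-invariant metric. Then $\overline\Or$ is the product of two nilpotent cones, and by [13] the series equals $\prod_i(1-t^{d_i})/(1-t)^{2N}$. For $S^3$ this gives the classical number $20$ of quadratic Killing tensors.}
\end{remark}

\begin{theorem}
All Killing tensors on $Q$ are decomposable if and only if both of the following conditions hold:

(a) the restriction $\C[\g]^G\to J$ is surjective;

(b) the closure $\overline\Or$ is a normal variety.
\end{theorem}

{\it Proof.}
The algebra $\D$ is a quotient of $\C[\g]$, so $\D^G$ is the image of $\C[\g]^G$. Hence (a) means that $J\subset\D$.

The image of $\D$ in $\K/J_+\K=\C[\Or]$ is $\C[\overline\Or]$. The boundary of $\Or$ has codimension at least two, so $\C[\Or]$ is the integral closure of $\C[\overline\Or]$. Hence (b) means that $\K=\D+J_+\K$.

Both conditions clearly hold if $\K=\D$. Conversely, together they give $\K_d\subset\D$ by induction on $d$. q.e.d.

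\section{Indecomposable Killing tensors}

Let $\varphi\in\K_V$, and suppose that all the tensors $\lambda(g\varphi(\xi))$, $\lambda\in V^*$, are decomposable. The surjection $\C[\g]\to\D$ has a $G$--equivariant linear section. Therefore $\varphi$ is the restriction of a $G$--equivariant polynomial map $\g\to V$. We shall exhibit maps $\varphi$ that have no such extension.

For the space $Sp(m+n)/Sp(m)Sp(n)$ we have $\g=\mathfrak{sp}(U)$, where $U=U'\oplus U''$ is an orthogonal sum of symplectic spaces of dimensions $2m$ and $2n$. The space $\p$ consists of the elements of $\g$ that map $U'$ to $U''$ and $U''$ to $U'$. Take a symplectic basis $v_1,\dots,v_{2m}$ of $U'$ and put
$$
\Psi(\xi)=v_1\wedge\dots\wedge v_{2m}\wedge\xi v_1\wedge\dots\wedge\xi v_{2m}\in\Lambda^{4m}U .
$$

\begin{theorem}
The functions $\lambda(g\Psi(\xi))$ are Killing tensors of degree $2m$. If $n\ge m+2$, some of them are indecomposable.
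\end{theorem}

{\it Proof.}
The map $\Psi$ is equivariant under $K=Sp(U')\times Sp(U'')$. In each term of $\xi\cdot\Psi(\xi)$, either a vector $\xi v_i$ occurs twice, or there are $2m+1$ vectors from $U'$. So (1.2) holds.

Write $U$ as an orthogonal sum $U_0\oplus U_1\oplus\dots\oplus U_m$. Here $U_0\subset U''$ has dimension $2(n-m)$, and each $U_i$ with $i\ge1$ is the sum of a symplectic plane in $U'$ and a symplectic plane in $U''$. Let $\xi_i\in\p$ interchange these two planes, with $\xi_i^2=1$ on $U_i$ and $\xi_i=0$ on the other summands. Let $\omega_i\in\Lambda^2U_i$ be the bivector dual to the symplectic form, and put $\omega=\sum_{i=0}^m\omega_i$. For $\xi=\sum x_i\xi_i$ and $y_i=x_i^2$ we get
$$
\Psi(\xi)=c\,y_1\cdots y_m\,\omega_1^2\cdots\omega_m^2,\qquad c\ne0 .
$$

By the first fundamental theorem for the symplectic group [25], every equivariant polynomial map $\g\to\Lambda^{4m}U$ is a polynomial in the traces of even powers of $\xi$ and in the bivectors $\theta_j=(\xi^{2j}\otimes1)\omega$, $j\ge0$. Odd powers give symmetric tensors and do not contribute. For our $\xi$, the traces are polynomials in the $y_i$, and
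$$
\theta_0=\omega,\qquad\theta_j=\sum_{i=1}^my_i^j\omega_i\quad(j\ge1).
$$

Set $y_2=\dots=y_m=1$ and $u=\omega_0+\omega_1$. Modulo $y_1^2$, all these expressions are polynomials in $y_1$, $u$, $y_1\omega_1$ and $\omega_2,\dots,\omega_m$. The only relations among the commuting elements $\omega_i$ are $\omega_0^{n-m+1}=0$ and $\omega_i^3=0$ for $i\ge1$.

Suppose that $\Psi$ extends equivariantly to $\g$. Comparing the coefficients of $y_1\omega_2^2\cdots\omega_m^2$, we obtain constants $A,B$ with
$$
c\,\omega_1^2=Au^2+Bu\omega_1=A\omega_0^2+(2A+B)\omega_0\omega_1+(A+B)\omega_1^2 .
$$
For $n-m\ge2$ the three monomials on the right are linearly independent. Then $A=B=0$ and $c=0$, a contradiction. q.e.d.

\begin{theorem}
The spaces $E_6/F_4$, $E_6/Spin(10)U(1)$, $E_7/E_6U(1)$ and $E_8/E_7SU(2)$ carry indecomposable Killing tensors of degrees $2$, $3$, $3$ and $5$ respectively.
\end{theorem}

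{\it Proof.}
The restricted Weyl groups are of types $A_2$, $B_2$, $C_3$ and $F_4$ [8]. So $J$ has a free generator $I$ of degree $d=3,4,4,6$ respectively. After the quadratic one, the next basic invariants of $E_6$, $E_7$, $E_8$ have degrees $5$, $6$, $8$. Hence in each case the invariants of $\g$ of degree $d$ are multiples of a power of the quadratic form, and $I$ is not the restriction of any of them.

The gradient $\nabla I:\p\to\p\subset\g$ is $K$--equivariant. Invariance of $I$ gives $[\xi,\nabla I(\xi)]=0$. So the functions
$$
\langle\eta,\Ad_g\nabla I(\xi)\rangle,\qquad\eta\in\g,
$$
are Killing tensors of degree $d-1$. If $\nabla I$ extended to an equivariant map $\chi:\g\to\g$, then $I$ would be the restriction of the invariant $\frac1d\langle\xi,\chi(\xi)\rangle$. This is impossible. q.e.d.

\section{Classification}

We first identify the orbit $\Or$. In the proof of lemma 3.1 we saw that $h$ is conjugate to the regular semisimple element $e+f\in\p$. A root vanishes on this element exactly when it vanishes on the Cartan subspace $\p_{e+f}$. Since $e$ is even, the weighted Dynkin diagram of $\Or$ has the label $0$ at the black vertices of the Satake diagram and the label $2$ at the white ones. In other words, $\Or$ is the Richardson orbit of the parabolic subgroup defined by the black vertices. The Satake diagrams are listed in [21], and the passage from weighted diagrams to partitions is described in [5].

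We shall use the following theorems.

\begin{itemize}
\item[(H)] (Helgason [9].) For an irreducible symmetric space, condition (a) holds except for the four spaces of theorem 4.2 and their duals.

\item[(N1)] (Kostant [13].) The closure of the regular nilpotent orbit is normal.

\item[(N2)] (Kraft and Procesi [15].) All nilpotent orbit closures in $\mathfrak{sl}_N$ are normal.

\item[(N3)] (Kraft and Procesi [16].) Consider a nilpotent class of the full orthogonal or symplectic group, with partition $\pi$. Its closure is normal unless $\pi$ has a minimal degeneration $\pi'$ of the following kind. After the common first rows and first columns of $\pi$ and $\pi'$ are erased, there remains the orthogonal pair $(2j,2j)>(2j-1,2j-1,1,1)$. Each erased column interchanges the orthogonal and symplectic types.

\item[(N4)] (Broer [3].) Suppose that the simple roots of a Levi subgroup are short and pairwise orthogonal, all roots of a simply laced system being counted as short. Then the closure of the corresponding Richardson orbit is normal.
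\end{itemize}

{\it Proof of theorem 0.1.}
By lemmas 1.1 and 1.2 we may assume that there is no flat factor, and we must decide when $\K=\D$. For a product of symmetric spaces, $J$ is the tensor product of the corresponding algebras and $\overline\Or$ is the product of the corresponding closures. So conditions (a) and (b) of theorem 3.2 hold for the product exactly when they hold for each factor. We may therefore assume that $Q$ is irreducible and compact.

The spaces in the list carry indecomposable tensors of the stated degrees. This follows from theorems 4.1 and 4.2, and from [17] for the Cayley plane.

Let $Q$ be any other space. Condition (a) holds by (H). We check (b), using Cartan's notation [8].

\smallskip

1) Compact simple groups and the types AI, CI, EI, EII, EV, EVIII, FI, G, together with $SO(2m)/SO(m)SO(m)$. The Satake diagram has no black vertices. So $\Or$ is regular and (N1) applies.

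\smallskip

2) Types AII and AIII. Here $\g=\mathfrak{sl}_N$, and (N2) applies.

\smallskip

3) Type BDI, $SO(m+n)/SO(m)SO(n)$ with $m<n$. In the standard representation, the positive eigenvalues of $h$ are $2,4,\dots,2m$, each of multiplicity one. So $\pi=(2m+1,1^{n-m-1})$. This class is connected, since it has odd parts. Erasing rows and columns from a hook never gives $(2j,2j)$, so (N3) applies.

\smallskip

4) Type CII, $Sp(m+n)/Sp(m)Sp(n)$ with $n=m$ or $n=m+1$. The positive eigenvalues of $h$ are $1,3,\dots,2m-1$ in the first case and $2,4,\dots,2m$ in the second, each of multiplicity two. So $\pi=(2m,2m)$ or $\pi=(2m+1,2m+1)$. To arrive at the pair in (N3), at least one column must be erased, because $\pi$ is symplectic. Then $\pi'$ has the same first column as $\pi$, so it has only two rows and cannot leave a diagram with four rows. Hence (N3) applies.

\smallskip

5) Types DIII and EVI. The algebra $\g$ is simply laced, and no two black vertices are adjacent. They are $\alpha_1,\alpha_3,\alpha_5,\dots$ for DIII and $\alpha_2,\alpha_5,\alpha_7$ for EVI. So (N4) applies.

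\smallskip

The remaining types are CII with $n\ge m+2$, EIII, EIV, EVII, EIX and FII. These are the spaces in the list. q.e.d.

\begin{remark}{\rm
For CII with $n\ge m+2$ the partition is $(2m+1,2m+1,1^{2(n-m-1)})$. Its degeneration $(2m,2m,2,2,1^{2(n-m-2)})$ is of the kind described in (N3). Thus the bound $n\ge m+2$, found in theorem 4.1 by a direct computation, is also the point at which the closure ceases to be normal in [16].}
\end{remark}

\begin{corollary}
Suppose that a simply connected symmetric space has no factor from the list in theorem 0.1. Then every differential operator with smooth coefficients that commutes with its Laplacian is a polynomial in Killing vector fields.
\end{corollary}

{\it Proof.}
The principal symbol of such an operator is a Killing tensor, so it is decomposable. Subtract a polynomial in Killing vector fields with the same symbol. The difference commutes with the Laplacian and has lower order, and we conclude by induction. q.e.d.

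\end{document}
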